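\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bE{\mathbb{E}}
\newcommand\bT{\mathbb{T}}
\newcommand\fR{\mathbf{R}}
\newcommand\fF{\mathbf{F}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Nonlinear stochastic systems of divergence type]
{Well-posedness and regularity by transport noise for nonlinear systems without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 60H50, 35K40, 35B65}

\keywords{Nonlinear systems of divergence type, Regularization by noise, Hilbert's nineteenth problem, Rank-one convexity}

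\begin{abstract}
We consider second-order systems on the torus whose flux is a nonlinear function of the gradient, and in which every component is transported by its own Brownian or fractional Brownian motion. Each equation is assumed elliptic only in its own unknown. This includes the gradient flows of uniformly rank-one convex energies with bounded Hessian, and also systems that are ill-posed without noise. We prove that there is a unique global solution with H\"older continuous gradient, and that it is almost surely smooth in space if the flux is smooth. If the Hurst index is below $1/2$, the noise may be arbitrarily small. For Brownian noise the intensity has to exceed a threshold independent of the initial data. The threshold cannot be removed from our estimate, and the result is false above $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the following system of stochastic partial differential equations (SPDEs) for $u=(u^1,\dots,u^m)$ on the torus $\bT^d=\fR^d/\mathbb{Z}^d$:
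\begin{equation}\label{main eqn}
du^\alpha=\Div a^\alpha(t,x,Du)\,dt+\sigma Du^\alpha\circ dW^\alpha_t,\quad \alpha=1,\dots,m;\qquad u(0,\cdot)=u_0.
\end{equation}
Here $d\geq1$, $m\geq 2$, and $W^1,\dots,W^m$ are independent $d$-dimensional fractional Brownian motions of Hurst index $H$. If $H=1/2$, they are Wiener processes and the last term is a Stratonovich differential. Repeated Greek indices are not summed. The fluxes $a^\alpha(t,x,\xi)\in\fR^d$ depend on all the rows $\xi^1,\dots,\xi^m\in\fR^d$ of the gradient. We assume that the $d\times d$ matrices $a^\alpha_\beta:=\partial a^\alpha/\partial\xi^\beta$ are bounded and that
\begin{equation}\label{diag}
a^\alpha_\alpha(t,x,\xi)\eta\cdot\eta\geq\delta_0|\eta|^2,\qquad \eta\in\fR^d,\quad \alpha=1,\dots,m.
\end{equation}
No sign or smallness condition is imposed on $a^\alpha_\beta$ for $\alpha\neq\beta$.

The basic example is $a=D\varphi$. For $\sigma=0$, system \eqref{main eqn} is then the gradient flow of $\int\varphi(Du)\,dx$, and the smoothness of its solutions is the parabolic form of Hilbert's nineteenth problem. For $m=1$ the answer is positive by the theorem of De Giorgi and Nash. For systems there are three obstacles.

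(a) Suppose that $\varphi$ is smooth and uniformly convex. Solutions are smooth if $d=2$ \cite{NS}, but in higher dimensions even stationary solutions can fail to be Lipschitz \cite{SY}. The De Giorgi--Nash theorem is false for systems \cite{DG,SJ,Mo}.

(b) The natural hypotheses in the vectorial calculus of variations are polyconvexity and quasiconvexity. Their uniform versions imply the Legendre--Hadamard condition
\begin{equation}\label{LH}
D^2\varphi(\xi)(z\otimes\eta,z\otimes\eta)\geq\delta_0|z|^2|\eta|^2,\qquad z\in\fR^m,\ \eta\in\fR^d,
\end{equation}
which implies \eqref{diag}. Here weak solutions can be nowhere $C^1$ \cite{MS,MRS}. To our knowledge, even the global existence of weak solutions is open under \eqref{LH} alone.

(c) Under \eqref{diag} alone the system need not be parabolic. For instance, if $m=2$ and
\begin{equation}\label{example}
a^1=\xi^1+2\xi^2,\qquad a^2=2\xi^1+\xi^2,
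\end{equation}
then $u^1-u^2$ solves the backward heat equation.

We prove that the noise removes all three obstacles. Let $H<1/2$ and $\sigma>0$, or let $H=1/2$ and $\sigma\geq\sigma_0$, where $\sigma_0$ does not depend on the size of the initial data or on the time horizon. Then \eqref{main eqn} has a unique global solution with continuous gradient, and
\begin{equation}\label{intro est}
\bE\sup_{t\leq T}|Du(t,\cdot)|^p_{C^\gamma(\bT^d)}\leq C\big(1+|u_0|_{C^{1+s}(\bT^d)}\big)^p .
\end{equation}
Here $\gamma<s$ are any two positive numbers below the De Giorgi--Nash exponent of \emph{scalar} equations, and $p$ is large. If $a$ is smooth, then with probability one $u(t,\cdot)\in C^\infty$ for all $t>0$. In the convex case this holds for every weak solution with initial data in $L_2$. Example \eqref{example} shows that \eqref{intro est} fails for $H=1/2$ and small $\sigma$, and that for $H>1/2$ there may be no solution, however large $\sigma$ is.

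We now describe the related work. I.~Kim and K.-H.~Kim \cite{KK} proved global solvability and H\"older estimates of the gradient for scalar SPDEs with leading part $D_i(a^{ij}(t,x,u)u_{x^j})$. Their theorem, like those in \cite{DMH,HWW}, rests on a reduction to the scalar De Giorgi--Nash estimate. Scalar equations with smooth transport noise are treated in \cite{ASV}. The gradient of a solution of \eqref{main eqn} satisfies a system with a leading part of this type, and for systems no such estimate is available.

The closest work is that of Beck and Flandoli \cite{BF}. They extended to stochastic systems a theorem of Kalita, which restricts the spread of the eigenvalues of the coefficients, and they asked whether noise can prevent singularities outside that class. Our theorems give a positive answer for systems of the form \eqref{main eqn}. Transport noise of high spatial frequency is known to prevent blow-up with high probability in several semilinear systems, by producing an additional viscosity in a scaling limit; see \cite{FL} and the recent papers \cite{Ag,AKT}. There the noise is chosen according to the size of the data. Superlinear noise can prevent blow-up almost surely; see \cite{Ba}. The noise in \eqref{main eqn} is linear and constant in space. Acting alone, it preserves every translation invariant norm of every component.

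Our approach is to view the $\alpha$-th equation in the frame that moves with $W^\alpha$. In this frame the other components sweep past quickly. After averaging over a short time, their contribution to the flux is almost independent of their position. Hence a time average of a difference quotient of $u^\alpha$ satisfies a scalar equation with a small free term, and the De Giorgi--Nash estimate closes the argument in a Besov norm. The smoothing effect of averaging along irregular paths is known from ordinary differential equations \cite{CG}. The way we split an average into a conditional mean and martingale differences is taken from stochastic sewing \cite{Le}. Uniqueness and higher regularity follow from a G{\aa}rding inequality that holds in expectation. It is related to the stabilization of linear ordinary differential equations by noise \cite{ACW}.

The results are stated in Section 2. Section 3 contains the deterministic tools, and Section 4 the a priori estimate. The main theorem is proved in Section 5, and the two remaining theorems in Section 6.

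Our notation is as follows. Functions on $\bT^d$ are identified with periodic functions on $\fR^d$. The spatial gradient is $D$, and $D^k$ is the collection of all spatial derivatives of order $k$. The norm and inner product of $L_2(\bT^d)$ are $|\cdot|_2$ and $(\cdot,\cdot)$. We put
$$
\Delta_hf=f(\cdot+h)-f,\qquad Q_r(t,y)=(t-r^2,t]\times B_r(y),
$$
and $(f)_Q$ is the mean of $f$ over $Q$. We fix a nonnegative $\zeta\in C_c^\infty(B_1)$ of unit integral and set $\zeta_r=r^{-d}\zeta(\cdot/r)$. Convolutions are taken in space. The parabolic H\"older space is denoted by $C^{\gamma/2,\gamma}$. When $\alpha$ is fixed, a prime denotes the remaining components, as in $\xi=(\xi^\alpha,\xi')$. Constants denoted by $N$ depend only on $d,m,\delta_0$ and the numbers $K,s,p$ introduced below. Constants denoted by $C$ may depend on further parameters.

\section{Main results}

Let $\tilde W^1,\dots,\tilde W^m$ be independent two-sided $d$-dimensional Wiener processes on a complete probability space $(\Omega,\cF,P)$. Let $\{\cF_t\}$ be the usual augmentation of the filtration generated by their increments. For $H\in(0,1)$ and $t\geq0$ put
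$$
W^\alpha_t=\int_{-\infty}^t\big((t-r)^{H-1/2}-|r|^{H-1/2}1_{r<0}\big)\,d\tilde W^\alpha_r,\qquad X^\alpha_t=\sigma W^\alpha_t .
$$
The process $X$ is adapted, we take it continuous, and $X_0=0$. For $0<\kappa\leq t$,
\begin{equation}\label{split}
X^\alpha_t=Y^\alpha+Z^\alpha,\qquad Z^\alpha:=\sigma\int_{t-\kappa}^t(t-r)^{H-1/2}\,d\tilde W^\alpha_r .
\end{equation}
Here $Y$ is $\cF_{t-\kappa}$-measurable. The vectors $Z^\alpha$ are independent of each other and of $\cF_{t-\kappa}$, and they are centered Gaussian with covariance $\varrho(\kappa)^2I$, where $\varrho(\kappa)=\sigma\kappa^H/\sqrt{2H}$. We say that the noise \emph{has strength} $\lambda$ if, for some $\kappa_0>0$,
\begin{equation}\label{strength}
\varrho(\kappa)\geq\lambda\sqrt\kappa,\qquad 0<\kappa\leq\kappa_0 .
\end{equation}
If $H=1/2$, this means $\sigma\geq\lambda$. If $H<1/2$ and $\sigma>0$, it holds for every $\lambda$. The proof of the main theorem uses no other property of $X$.

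\begin{definition}\label{def sol}
Let $u$ be an adapted continuous $L_2(\bT^d)$-valued process such that $Du\in L_2((0,T)\times\bT^d)$ (a.s.). We write $du^\alpha=\Div\fF^\alpha dt+Du^\alpha\circ dX^\alpha_t$ if the functions
\begin{equation}\label{frame}
v^\alpha(t,y):=u^\alpha(t,y-X^\alpha_t),\qquad J^\alpha(t,y):=\fF^\alpha(t,y-X^\alpha_t)
\end{equation}
satisfy $\partial_tv^\alpha=\Div J^\alpha$ in the sense of distributions (a.s.). If this holds with $\fF=a(t,x,Du)$ and $u(0)=u_0$, then $u$ is a \emph{weak solution} of \eqref{main eqn}. It is a \emph{regular solution} if, in addition, $u$ and $Du$ are continuous on $[0,T]\times\bT^d$ (a.s.).
\end{definition}

For a smooth path $X$ this definition is the chain rule. For $H=1/2$, It\^o's formula applied to the Fourier coefficients shows that it is equivalent to the It\^o equation
$$
du^\alpha=\Big[\Div\fF^\alpha+\frac{\sigma^2}{2}\Delta u^\alpha\Big]dt+\sigma Du^\alpha\cdot dW^\alpha_t .
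$$
Translations are isometries of $L_2$. Hence, if $\fF\in L_2((0,T)\times\bT^d)$, the noise does not appear in the energy identity
\begin{equation}\label{energy}
|u(t)|_2^2=|u(0)|_2^2-2\sum_\alpha\int_0^t(Du^\alpha,\fF^\alpha)\,dr .
\end{equation}

\begin{assumption}[Continuity]\label{as con}
The function $a(t,x,\xi)$ is nonrandom, and $a$ and $a^\alpha_\beta$ are continuous on $[0,\infty)\times\bT^d\times\fR^{md}$. There is a constant $L$ such that
$$
|a(t,x,\xi)-a(t,y,\xi)|\leq L|x-y|(1+|\xi|).
$$
\end{assumption}

\begin{assumption}[Ellipticity of the diagonal blocks]\label{as el}
There are constants $0<\delta_0\leq K$ such that \eqref{diag} holds and the operator norms of all $a^\alpha_\beta$ are at most $K$.
\end{assumption}

We call $a$ \emph{smooth} if its derivatives of all orders in $(x,\xi)$ exist and are continuous in $(t,x,\xi)$. By $\gamma_0=\gamma_0(d,\delta_0,K)\in(0,1)$ we denote the De Giorgi--Nash exponent from Lemma \ref{DGN}. We fix
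$$
0<\gamma<s<\gamma_0,\qquad p>\frac{d+2}{s-\gamma},\qquad 0<T<\infty .
$$

\begin{theorem}\label{main thm}
There is a constant $\sigma_0=\sigma_0(d,m,\delta_0,K,\gamma,s,p)$ with the following property. Suppose that Assumptions \ref{as con} and \ref{as el} hold and that
\begin{equation}\label{noise}
H<1/2,\ \ \sigma>0\qquad\text{or}\qquad H=1/2,\ \ \sigma\geq\sigma_0 .
\end{equation}
Let $u_0$ be $\cF_0$-measurable with $|u_0|_{C^{1+s}}\leq U$ (a.s.), where $U$ is a constant. Then \eqref{main eqn} has a unique regular solution $u$ on $[0,T]$. With $v$ given by \eqref{frame},
\begin{equation}\label{main est}
\bE\sup_{t\leq T}|Du(t)|^p_{C^\gamma}+\bE|Dv|^p_{C^{\gamma/2,\gamma}([0,T]\times\bT^d)}\leq C(1+U)^p,
\end{equation}
where $C=C(d,m,\delta_0,K,L,\gamma,s,p,T,H,\sigma)$. If $a$ is smooth, then almost surely all spatial derivatives of $u$ exist and are continuous on $(0,T]\times\bT^d$.
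\end{theorem}

For monotone fluxes no regularity of the initial data or of the solution has to be assumed.

\begin{theorem}\label{mono thm}
The constant $\sigma_0$ can be chosen so that the following also holds. Suppose that Assumptions \ref{as con}, \ref{as el} and condition \eqref{noise} hold, and that
\begin{equation}\label{mono}
(a(t,x,\xi)-a(t,x,\bar\xi))\cdot(\xi-\bar\xi)\geq\delta_0|\xi-\bar\xi|^2 .
\end{equation}
Then for every nonrandom $u_0\in L_2(\bT^d)$ there is a unique weak solution of \eqref{main eqn}. For $t_*\in(0,T)$ it satisfies
\begin{equation}\label{mono est}
\bE|Dv|^p_{C^{\gamma/2,\gamma}([t_*,T]\times\bT^d)}\leq C(1+|u_0|_2)^p,
\end{equation}
where $C$ depends also on $t_*$. If $a$ is smooth, then almost surely all spatial derivatives of $u$ exist and are continuous on $(0,T]\times\bT^d$.
\end{theorem}

The last theorem concerns the necessity of \eqref{noise}.

\begin{theorem}\label{sharp thm}
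Let $m=2$ and let $a$ be given by \eqref{example}.

(i) If $H>1/2$ and $\sigma\geq0$, then there is $u_0\in C^\infty(\bT^d)$ for which \eqref{main eqn} has no weak solution on any time interval.

(ii) If $H=1/2$ and $\sigma^2<6$, then \eqref{main est} fails.
\end{theorem}

\begin{remark}
(i) Theorem \ref{main thm} applies to $a=D\varphi(\xi)+f(x)$ if $f$ is Lipschitz, $\varphi\in C^2$ has bounded second derivatives, and \eqref{LH} holds. To see this, take the coordinate vectors for $z$. Since $\sigma_0$ does not depend on $T$, the solution exists on $[0,\infty)$.

(ii) Theorem \ref{mono thm} is false for $\sigma=0$. Let $u_*$ be one of the non-Lipschitz homogeneous minimizers in \cite{SY}, with integrand $\varphi$. Let $\chi$ be a cut-off function with small support that equals $1$ near the origin. On $\bT^d$ the function $\Div D\varphi(D(\chi u_*))$ is smooth and has mean zero, so it equals $-\Div f$ with a smooth $f$. Thus $\chi u_*$ is a singular stationary solution for $a=D\varphi+f$. With noise, the solution starting from $\chi u_*$ is smooth for all $t>0$.

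(iii) The components must not all be driven by the same path. In that case, if $a$ does not depend on $x$, the substitution \eqref{frame} removes the noise.

(iv) We do not treat boundary value problems, or fluxes that depend on $\omega$ or on $u$ itself. Without \eqref{mono}, uniqueness is asserted only among regular solutions.
\end{remark}

\section{Auxiliary results on deterministic equations}

We need the De Giorgi--Nash theorem in the following form.

\begin{lemma}\label{DGN}
There is $\gamma_0=\gamma_0(d,\delta_0,K)\in(0,1)$ with the following property. Let $b$ be a measurable $d\times d$ matrix function such that
\begin{equation}\label{b el}
b\eta\cdot\eta\geq\delta_0|\eta|^2,\qquad|b\eta|\leq K|\eta|,\qquad \eta\in\fR^d.
\end{equation}
Let $p>d+2$, and let $w$ be a continuous real-valued weak solution of $\partial_tw=\Div(bDw+G)$ in $Q_R=Q_R(t,y)$. Then for $r\leq R/2$ and $c\in\fR$,
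$$
\osc_{Q_r(t,y)}w\leq N(r/R)^{\gamma_0}\big(|w-c|^p\big)_{Q_R}^{1/p}+NR\big(|G|^p\big)_{Q_R}^{1/p}.
$$
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. The solution of the same equation with zero values on the parabolic boundary is bounded by $N\|G\|_{L_p}$; see \cite[Chapter III, \S7]{LSU}. Subtract it from $w-c$. To the difference apply the local boundedness and interior H\"older estimates for the homogeneous equation \cite[Chapter III, \S\S8, 10]{LSU}.
\end{proof}

\begin{lemma}\label{chain}
Let $a$ be smooth, $k\geq1$ and $\varepsilon>0$. Let $\xi:\bT^d\to\fR^{md}$ be a smooth function which is bounded by $\Lambda$ and has modulus of continuity $\varpi$. Then for $t\leq T$ and every multi-index $\nu$ with $|\nu|=k$,
$$
\Big|D^\nu\big[a^\alpha(t,\cdot,\xi)\big]-\sum_\beta a^\alpha_\beta(t,\cdot,\xi)D^\nu\xi^\beta\Big|_2\leq\varepsilon|D^k\xi|_2+C(\varepsilon,k,\Lambda,\varpi,a,T).
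$$
\end{lemma}

\begin{proof}
By the chain rule, the function on the left is bounded by a sum of terms $C\prod_i|D^{k_i}\xi|$ with $1\leq k_i<k$ and $\sum_ik_i\leq k$, the empty product included. Hence it is at most $C(1+\sum_{j=1}^{k-1}|D^j\xi|^{k/j})$. Write $\xi=\zeta_r*\xi+f$. The derivatives of $\zeta_r*\xi$ are bounded in terms of $r$ and $\Lambda$. The Gagliardo--Nirenberg inequality gives
$$
\|D^jf\|_{L_{2k/j}}^{k/j}\leq C\|f\|_{L_\infty}^{k/j-1}|D^kf|_2\leq C\varpi(r)^{k/j-1}|D^k\xi|_2,\qquad 1\leq j<k,
$$
with $C$ independent of $r$. It remains to take $r$ small.
\end{proof}

Since \eqref{main eqn} may be ill-posed for a fixed path, we approximate it by
\begin{equation}\label{app eqn}
du^\alpha=\Div a^\alpha(t,x,Du^\alpha,\Pi Du')\,dt+Du^\alpha\circ dX^\alpha_t,\qquad u(0)=u_0 .
\end{equation}
From now on $\Pi$ denotes either the identity or the convolution with some $\zeta_r$. In both cases $\Pi$ commutes with translations and is a contraction in every $L_q(\bT^d)$. Assumptions \ref{as con} and \ref{as el} are in force in the rest of the article.

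\begin{lemma}\label{app lem}
Let $a$ be smooth and let $\Pi$ be a convolution. Let $u_0$ be $\cF_0$-measurable, and suppose that $u_0$ and each of its derivatives are bounded by nonrandom constants. Then \eqref{app eqn} has a regular solution, and each of its spatial derivatives is bounded on $[0,T]\times\bT^d$ by a nonrandom constant.
\end{lemma}

\begin{proof}
Fix $\omega$. The constants below depend on $\Pi$ but not on $\omega$. Apply \eqref{energy} to the derivatives of a smooth solution, and use \eqref{diag}, Lemma \ref{chain} and the bound $|\Pi D^{j}u|_2\leq C|u|_2$. This gives
\begin{equation}\label{Hk}
\frac{d}{dt}\|u\|^2_{W^k_2}+\delta_0\|Du\|^2_{W^k_2}\leq C(1+|u|_2^2),\qquad k=0,1,\dots
\end{equation}
For $k=0$ the constant does not depend on $u$. For $k\geq1$ it depends on $u(t)$ only through a bound and a modulus of continuity of $Du(t)$. Translations commute with Fourier projections, so \eqref{Hk} also holds for the Fourier--Galerkin approximations. Using it first with one $k>d/2+2$ and then with all $k$, we obtain a solution, smooth in $x$, on a nonrandom interval $[0,t']$ with $t'\leq1$. By \eqref{Hk} this solution can be continued, with bounds for all derivatives, as long as $Du$ stays bounded and equicontinuous in $x$.

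We check that it does. By \eqref{Hk} with $k=0$, the quantities $|u|_2$ and $\int|Du|_2^2\,dt$ and all derivatives of $\Pi u$ are bounded. Therefore $w=v^\alpha_{y^i}$ satisfies $\partial_tw=\Div(bDw+G)$ with \eqref{b el} and $|G|\leq C(1+|Dv^\alpha|)$. Let $\Lambda$ be the supremum of $|Dv|$ over an interval of existence $[0,t'']\subset[0,T]$. For $t'\leq t\leq t''$, Lemma \ref{DGN} with $R=\sqrt{t'}$, $r=R/2$ and $c=0$ gives
$$
|w(t,y)|\leq C+C\big(|Dv|^p\big)^{1/p}_{Q_R(t,y)}\leq C+C\Lambda^{1-2/p}.
$$
Hence $\Lambda\leq C$. The same lemma with $R=\sqrt r$ now shows that $\osc_{Q_r(t,y)}w\leq Cr^{\gamma_0/2}$ for $t\geq t'$ and small $r$. Thus the solution exists on $[0,T]$ with the required bounds.

The difference $w$ of two solutions satisfies $\frac d{dt}|w|_2^2\leq C|w|_2^2$, so the solution is unique. By compactness and uniqueness, $u(t)$ depends continuously on $u_0$ and $X|_{[0,t]}$. Hence $u$ is adapted.
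\end{proof}

\section{A priori estimate}

In this section $u$ is a regular solution of \eqref{app eqn} with $|u_0|_{C^{1+s}}\leq U$, and $v,J$ are given by \eqref{frame}. We set $v(t)=u_0$ and $J(t)=0$ for $t<0$, so that $\partial_tv=\Div J$ on $(-1,T)\times\bT^d$. For $t_0\geq-1$ put
$$
\|f\|_{[t_0]}^p=\bE\int_{t_0}^T\!\!\int_{\bT^d}|f|^p\,dy\,dt,\qquad S(t_0)=1+\sup_{h\neq0}|h|^{-s}\|\Delta_hDv\|_{[t_0]} .
$$
We assume that $S(-1)<\infty$. The constants $C,c,c_1,r_0$ depend only on $d,m,\delta_0,K,L,\gamma,s,p,\kappa_0$ and an upper bound for $T$. In particular, they do not depend on $\Pi$.

We will often use that the norm $\|\cdot\|_{[t_0]}$ is invariant under translations in $y$, even if they depend on $(\omega,t)$. Note also that $Dv$ has spatial mean zero. Thus $Dv=-\int_{[0,1]^d}\Delta_hDv\,dh$ and
\begin{equation}\label{low}
\|Dv\|_{[t_0]}\leq NS(t_0),\qquad\|Dv-\zeta_r*Dv\|_{[t_0]}\leq r^sS(t_0).
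\end{equation}

\begin{lemma}\label{time lem}
There is $r_0\in(0,1)$ such that for $0<r\leq r_0$, $0\leq r'\leq r^2$ and $|h|\leq r$,
\begin{gather}
\|D\Div(\zeta_r*J)\|_{[t_0]}\leq Nr^{s-2}S(t_0),\label{flux}\\
\|Dv(t-r',y+h)-Dv(t,y)\|_{[t_0+r^2]}\leq Nr^sS(t_0).\label{incr}
\end{gather}
Moreover, for $t_0<t_1<T$ and with $C$ depending also on $t_1-t_0$,
\begin{equation}\label{embed}
\bE|Dv|^p_{C^{\gamma/2,\gamma}([t_1,T]\times\bT^d)}\leq CS(t_0)^p .
\end{equation}
\end{lemma}

\begin{proof}
By the assumptions on $a$ and \eqref{low},
$$
\|\Delta_hJ\|_{[t_0]}\leq(N|h|^s+C|h|)S(t_0)\leq N|h|^sS(t_0),\qquad|h|\leq r_0,
$$
if $r_0$ is small. This gives \eqref{flux}, because $\int D^2\zeta_r=0$. In \eqref{incr} the spatial shift costs $r^sS(t_0)$. For the shift in time, replace $Dv$ by $\zeta_r*Dv$ using \eqref{low}. Then apply \eqref{flux} to $\partial_t(\zeta_r*Dv)=D\Div(\zeta_r*J)$.

To prove \eqref{embed}, let $O_r$ be the supremum, over the cylinders $Q=Q_r(t,y)$ with $t_1\leq t\leq T$, of the mean of $|Dv(P)-Dv(P')|$ over $(P,P')\in Q\times Q$. For small $r$, Jensen's inequality and \eqref{incr} give
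$$
\bE O_r^p\leq Nr^{-d-2}\sup_{0\leq r'\leq r^2,\,|h|\leq2r}\|Dv(t-r',y+h)-Dv(t,y)\|^p_{[t_1-r^2]}\leq Nr^{sp-d-2}S(t_0)^p .
$$
Since $(s-\gamma)p>d+2$, summation over small dyadic $r$ yields $\bE\sup_r(r^{-\gamma}O_r)^p\leq CS(t_0)^p$. By Campanato's telescoping argument this supremum controls the H\"older seminorm of $Dv$. The seminorm controls the norm, because $Dv$ has mean zero.
\end{proof}

The next lemma is the main step of the proof.

\begin{lemma}\label{key lem}
There is $\lambda_0=\lambda_0(d,m,\delta_0,K,s,p)$ such that, if the noise has strength $\lambda_0$, the following holds for some $c\in(0,r_0]$. Let $-1\leq t_0<t_1\leq T$, $t_1-t_0\leq1$, and $\varepsilon=c\sqrt{t_1-t_0}$. Then
\begin{equation}\label{key}
S(t_1)\leq\frac12S(t_0)+C(1+U1_{t_0<0})+C\varepsilon^{-s}\|\zeta_\varepsilon*Dv\|_{[t_1]} .
\end{equation}
\end{lemma}

\begin{proof}
Write $S=S(t_0)$ and $U_0=U1_{t_0<0}$. We will choose $\theta\in(0,1/4)$ and an integer $n\geq1$, and take $\lambda_0=n^2$. Given $h\neq0$, put
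$$
R=|h|/\theta,\qquad\ell=\theta|h|,\qquad\kappa=\ell^2/n^2,\qquad Mf(t)=\frac1{n\kappa}\int_{t-n\kappa}^tf(r)\,dr .
$$
In Steps 1--3 we assume that
\begin{equation}\label{small h}
R\leq r_0,\qquad\kappa\leq\kappa_0,\qquad4R^2\leq t_1-t_0 .
\end{equation}
Then $\varrho:=\varrho(\kappa)\geq n\ell$ by \eqref{strength}, and $n\kappa=\ell^2/n\leq R^2$. We abbreviate $\|\cdot\|=\|\cdot\|_{[t_1-2R^2]}$. Fix $\alpha$ and a coordinate vector $e_i$. Set $e=\ell e_i$ and $\bar e=(e,\dots,e)\in(\fR^d)^{m-1}$.

\smallskip
{\bf Step 1.} We decompose $\Delta_eJ^\alpha$.

For $t>0$ and $z=(z^\beta)_{\beta\neq\alpha}\in(\fR^d)^{m-1}$ define the function of $y$
$$
\Psi(t,t',z)=a^\alpha\Big(t,\,y-X^\alpha_t,\,Dv^\alpha(t',y),\,\big(\Pi Dv^\beta(t',y-X^\alpha_t+z^\beta)\big)_{\beta\neq\alpha}\Big),
$$
and let $\Psi=0$ for $t\leq0$. Then $J^\alpha(t)=\Psi(t,t,X'_t)$. By the Lipschitz continuity of $a$ in $\xi$, \eqref{incr}, and the definition of $S$,
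\begin{gather}
\|\Psi(t,t,z)-\Psi(t,t-\kappa,z)\|\leq N\kappa^{s/2}S,\label{psi1}\\
\|\Psi(t,t-\kappa,z+z_1)-\Psi(t,t-\kappa,z)\|\leq N|z_1|^sS.\label{psi2}
\end{gather}
Here $z$ may depend on $(\omega,t)$, and $z_1$ is any constant vector.

For $t>0$ we pass from $J^\alpha(t,y)$ to $J^\alpha(t,y+e)$ in three moves. First shift the components $\beta\neq\alpha$, then $Dv^\alpha$, and then the argument $x$ of $a^\alpha$. This gives
$$
\Delta_eJ^\alpha=\big[\Psi(t,t,X'_t+\bar e)-\Psi(t,t,X'_t)\big]+b\,\Delta_eDv^\alpha+E_1 .
$$
The matrix $b$ is a mean of $a^\alpha_\alpha$ along a segment, so it satisfies \eqref{b el}. Also $\|E_11_{t>0}\|\leq C\ell S$ by Assumption \ref{as con} and \eqref{low}. Put $b=\delta_0I$ for $t\leq0$, and
$$
F(t)=\big[\Psi(t,t-\kappa,X'_t+\bar e)-\Psi(t,t-\kappa,X'_t)\big]1_{t\geq\kappa}.
$$
We claim that
\begin{equation}\label{decomp}
\Delta_eJ^\alpha=b\,\Delta_eDv^\alpha+F+E,\qquad\|E\|\leq N\ell^s(n^{-s}S+U_0)+C\ell S .
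\end{equation}
On $\{t\geq\kappa\}$ this follows from \eqref{psi1}. Times $t<\kappa$ enter the norm only if $t_0<0$. For $0<t<\kappa$ we have $v(t-\kappa)=u_0$, so the bracket in the definition of $F$ is bounded by $N\ell^sU$, and \eqref{psi1} applies again. For $t<0$ we have $E=-\delta_0\Delta_eDu_0^\alpha$. This proves \eqref{decomp}.

\smallskip
{\bf Step 2.} We show that the time average of $F$ is small:
\begin{equation}\label{aver}
\|MF\|_{[t_1-R^2]}\leq N(n^{s-1}+n^{-1/2})\ell^sS .
\end{equation}

For $t\geq\kappa$ write $X'_t=Y'+Z'$ as in \eqref{split}, and let $g$ be the Gaussian density of $Z'$. For fixed $z$, the function $\Psi(t,t-\kappa,Y'+z)$ is measurable with respect to the $\sigma$-field generated by $\cF_{t-\kappa}$ and $Z^\alpha$. The vector $Z'$ is independent of this $\sigma$-field. Hence the corresponding conditional expectation of $F(t)$ is
$$
\bar F(t)=\int\big[\Psi(t,t-\kappa,Y'+z)-\Psi(t,t-\kappa,Y')\big]\big(g(z-\bar e)-g(z)\big)\,dz .
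$$
We have used here that $g(\cdot-\bar e)-g$ has integral zero. Set $\bar F=0$ for $t<\kappa$. By Minkowski's inequality, \eqref{psi2} and $\varrho\geq n\ell$,
$$
\|\bar F\|\leq NS\int|z|^s|g(z-\bar e)-g(z)|\,dz\leq NS\ell\int(|z|+\ell)^s|Dg(z)|\,dz\leq NS\ell\varrho^{s-1}\leq Nn^{s-1}\ell^sS .
$$

Let $\Phi=F-\bar F$. Then $\|\Phi\|\leq N\ell^sS$ by \eqref{psi2} and the last estimate. Moreover, $\Phi(t,y)$ is $\cF_t$-measurable and $\bE[\Phi(t,y)\,|\,\cF_{t-\kappa}]=0$ for almost all $(t,y)$. We have
$$
M\Phi(t,y)=\frac1\kappa\int_0^\kappa\frac1n\sum_{j=1}^n\Phi_j\,dr,\qquad\Phi_j:=\Phi(t-r-(n-j)\kappa,y),
$$
and $\Phi_1,\dots,\Phi_n$ are martingale differences. By Burkholder's inequality,
$$
\bE\Big|\sum_j\Phi_j\Big|^p\leq Nn^{p/2-1}\sum_j\bE|\Phi_j|^p .
$$
Integrating in $(t,y)$ we get $\|M\Phi\|_{[t_1-R^2]}\leq Nn^{-1/2}\|\Phi\|$. Since $\|M\bar F\|_{[t_1-R^2]}\leq\|\bar F\|$, estimate \eqref{aver} follows.

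\smallskip
{\bf Step 3.} We apply the De Giorgi--Nash estimate to $w:=\ell^{-1}M\Delta_ev^\alpha$.

By \eqref{decomp}, this function satisfies the scalar equation $\partial_tw=\Div((Mb)Dw+G)$, where $Mb$ satisfies \eqref{b el} and
$$
\ell G=\big[M(b\,\Delta_eDv^\alpha)-(Mb)\,M\Delta_eDv^\alpha\big]+MF+ME .
$$
The bracket is the mean, over $r,r'\in(0,n\kappa)$, of
$$
b(t-r)\,\Delta_e\big(Dv^\alpha(t-r)-Dv^\alpha(t-r')\big).
$$
By \eqref{incr} its norm is at most $N(n\kappa)^{s/2}S=Nn^{-s/2}\ell^sS$. Together with \eqref{decomp} and \eqref{aver}, this gives
\begin{equation}\label{G est}
\ell\|G\|_{[t_1-R^2]}\leq N\ell^s\big((n^{-s/2}+n^{s-1})S+U_0\big)+C\ell S .
\end{equation}
Next, $w(t,y)$ is a mean of the values $v^\alpha_{y^i}(t-r,y+\vartheta e)$ with $0<r<n\kappa$ and $0<\vartheta<1$. Therefore \eqref{incr} yields, for $0\leq r'\leq R^2$ and $|h'|\leq R$,
$$
\|w-v^\alpha_{y^i}\|_{[t_1]}\leq N\ell^sS,\qquad\|w(t-r',y+h')-w(t,y)\|_{[t_1]}\leq NR^sS .
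$$
For each $(\omega,t,y)$ with $t\geq t_1$, apply Lemma \ref{DGN} in $Q_R(t,y)$ with $r=2|h|$ and with the constant $w(t,y)$. Raise the result to the power $p$ and integrate in $(\omega,t,y)$. By Fubini's theorem,
$$
\|\Delta_hw\|_{[t_1]}\leq N\theta^{\gamma_0}R^sS+NR\|G\|_{[t_1-R^2]} .
$$
We insert \eqref{G est}, use $R/\ell=\theta^{-2}$, and sum over $\alpha$ and $i$. The result is
\begin{equation}\label{gain}
\frac{\|\Delta_hDv\|_{[t_1]}}{|h|^s}\leq N\Big[\theta^s+\theta^{\gamma_0-s}+\frac{n^{-s/2}+n^{s-1}}{\theta^2}\Big]S+\frac{C|h|^{1-s}}{\theta}S+\frac{N}{\theta^2}U_0 .
\end{equation}

\smallskip
{\bf Step 4.} We choose the parameters.

Since $0<s<\gamma_0<1$, we can fix first $\theta$ and then $n$ so that the first term on the right of \eqref{gain} is at most $S/4$. These choices depend only on $d,m,\delta_0,K,s,p$. Then take $c_1>0$ so small that, for $|h|\leq c_1\sqrt{t_1-t_0}$, condition \eqref{small h} holds and the second term is at most $S/4$. For the remaining $h$, \eqref{low} gives
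$$
|h|^{-s}\|\Delta_hDv\|_{[t_1]}\leq2\big(c_1\sqrt{t_1-t_0}\big)^{-s}\big(\varepsilon^sS+\|\zeta_\varepsilon*Dv\|_{[t_1]}\big).
$$
Taking $c\leq r_0$ with $2(c/c_1)^s\leq1/2$, we obtain \eqref{key}.
\end{proof}

\begin{corollary}\label{apriori}
If the noise has strength $\lambda_0$, then $S(-1)\leq C(1+U)$ and \eqref{main est} holds.
\end{corollary}

\begin{proof}
We have $S(-1)\leq S(0)+NU$ and $S(-1)<\infty$. So \eqref{key} with $t_0=-1$ and $t_1=0$ gives
$$
S(-1)\leq C\big(1+U+\|\zeta_c*Dv\|_{[0]}\big).
$$
This remains true, with the same constants, if $T$ is replaced by any $t\in(0,T]$. Denote the corresponding value of $S(-1)$ by $S_t$. By the equation and \eqref{flux}, $\bE\|\zeta_c*Dv(t)\|^p_{L_p}\leq CU^p+CS_t^p$. Therefore
$$
S_t^p\leq C(1+U)^p+C\int_0^tS_r^p\,dr .
$$
Gronwall's lemma gives the first assertion. The second follows from \eqref{embed}, since each $Du^\alpha(t)$ is a translate of $Dv^\alpha(t)$.
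\end{proof}

\section{Proof of Theorem \ref{main thm}}

We begin with the estimate behind uniqueness. It concerns the linear system
\begin{equation}\label{lin eqn}
dw^\alpha=\Div\Big(A^\alpha_\alpha Dw^\alpha+\sum_{\beta\neq\alpha}A^\alpha_\beta\Pi Dw^\beta+f^\alpha\Big)dt+Dw^\alpha\circ dX^\alpha_t .
\end{equation}

\begin{lemma}\label{lin lem}
There is $\lambda_1=\lambda_1(d,m,\delta_0,K)$ such that the following holds if the noise has strength $\lambda_1$. Let $\tau\leq T$ be a stopping time. Let $A^\alpha_\beta(t,x)$ be continuous adapted matrices of norm at most $K$, with $A^\alpha_\alpha\eta\cdot\eta\geq\delta_0|\eta|^2$. Suppose that they have a nonrandom modulus of continuity $\varpi$ on $[0,\tau)\times\bT^d$. If $w$ satisfies \eqref{lin eqn} and $\bE\int_0^\tau|Dw|_2^2\,dt<\infty$, then
\begin{equation}\label{lin est}
\bE\sup_{t\leq\tau}|w(t)|_2^2+\bE\int_0^\tau|Dw|_2^2\,dt\leq C\,\bE\Big[|w(0)|_2^2+\int_0^\tau|f|_2^2\,dt\Big],
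\end{equation}
where $C=C(d,m,\delta_0,K,T,\kappa_0,\varpi)$.
\end{lemma}

\begin{proof}
In this proof $N$ does not depend on $s$ and $p$. We may assume that the right side of \eqref{lin est} is finite. By \eqref{energy}, so is
$$
\cE:=\bE\Big[|w(0)|_2^2+|w(\tau)|_2^2+\int_0^\tau\big(|Dw|_2^2+|f|_2^2\big)dt\Big].
$$
Let $\varepsilon\in(0,1)$, and let the noise have strength $\varepsilon^{-2}$. We claim that for $\alpha\neq\beta$,
\begin{equation}\label{garding}
\Big|\bE\int_0^\tau(Dw^\alpha,A^\alpha_\beta\Pi Dw^\beta)\,dt\Big|\leq N\varepsilon\cE+C_\varepsilon\,\bE\int_0^\tau|w|_2^2\,dt .
\end{equation}

Let $\tilde A(t)$ be a Fej\'er mean of $A^\alpha_\beta((t-\kappa_1)\vee0,\cdot)$. Its order and $\kappa_1>0$ can be chosen, in terms of $\varepsilon$ and $\varpi$, so that $|\tilde A-A^\alpha_\beta|\leq\varepsilon$ for $t<\tau$. Also $|\tilde A|\leq K$. It suffices to prove \eqref{garding} with $\tilde A$ in place of $A^\alpha_\beta$.

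For $j\geq0$ let $P_j$ be the orthogonal projection onto the Fourier modes $k$ with $2^j\leq|k|<2^{j+1}$. We must estimate the sum of
$$
I_{jl}:=\bE\int_0^\tau(P_jDw^\alpha,\tilde A\,\Pi P_lDw^\beta)\,dt,\qquad j,l\geq0 .
$$
Since $\tilde A$ is a trigonometric polynomial of nonrandom degree, there is a nonrandom $j_0$ such that $I_{jl}=0$ whenever $j\vee l\geq j_0$ and $|j-l|\geq2$. We increase $j_0$ so that $4^{1-j_0}\leq\kappa_0\wedge\kappa_1$. The terms with $j\vee l<j_0$ are bounded by the last term of \eqref{garding}.

Now let $j\vee l\geq j_0$ and $|j-l|\leq1$, and put $\kappa=\varepsilon^24^{-j}$. Let $v$ and $J$ be obtained by \eqref{frame} from $w$ and the flux in \eqref{lin eqn}. Set
$$
\cE_j=\bE\Big[|P_jv(0)|_2^2+|P_jv(\tau)|_2^2+\int_0^\tau\big(|P_jDv|_2^2+|P_jJ|_2^2\big)dt\Big],
$$
so that $\sum_j\cE_j\leq N\cE$. For $t\in\fR$ put
$$
\phi(t)=P_jDv^\alpha(t)1_{0\leq t<\tau},\qquad\psi(t)=\Pi P_lDv^\beta(t)1_{0\leq t<\tau}.
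$$
Then
\begin{equation}\label{Ijl}
I_{jl}=\bE\int_0^{T+\kappa}\big(\phi(t,\cdot+X^\alpha_t),\,\tilde A(t)\psi(t,\cdot+X^\beta_t)\big)\,dt .
\end{equation}
The distributional time derivative of $\phi$ consists of $P_jD\Div J^\alpha$ on $(0,\tau)$ and of the jumps $P_jDv^\alpha(0)$ at $0$ and $-P_jDv^\alpha(\tau)$ at $\tau$. Its convolution with $1_{[0,\kappa)}$ is $\phi(t)-\phi(t-\kappa)$. Hence
\begin{align*}
\bE\int_{\fR}|\phi(t)-\phi(t-\kappa)|_2^2\,dt
&\leq N\kappa^216^j\,\bE\int_0^\tau|P_jJ|_2^2\,dt+N\kappa4^j\,\bE\big[|P_jv(0)|_2^2+|P_jv(\tau)|_2^2\big]\\
&\leq N\varepsilon^2\cE_j .
\end{align*}
The same estimate holds for $\psi$, with $\cE_l$. So replacing $\phi(t,\cdot)$ and $\psi(t,\cdot)$ in \eqref{Ijl} by $\phi(t-\kappa,\cdot)$ and $\psi(t-\kappa,\cdot)$ changes $I_{jl}$ by at most $N\varepsilon(\cE_j+\cE_l)$.

The new integrand vanishes for $t<\kappa$. For $t\geq\kappa$ the functions $\phi(t-\kappa)$, $\psi(t-\kappa)$ and $\tilde A(t)$ are $\cF_{t-\kappa}$-measurable. We use \eqref{split} and integrate first with respect to $Z^\beta$, which is independent of $\cF_{t-\kappa}$ and $Z^\alpha$. This multiplies the $k$-th Fourier coefficient of $\psi(t-\kappa)$ by $\exp(-2\pi^2\varrho(\kappa)^2|k|^2)$. This factor is at most $\varepsilon$, because
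$$
\varrho(\kappa)|k|\geq\varepsilon^{-2}\sqrt\kappa\,2^{j-1}=1/(2\varepsilon).
$$
Thus $|I_{jl}|\leq N\varepsilon(\cE_j+\cE_l)$, and summation proves \eqref{garding}.

Now take expectations in \eqref{energy} at time $\tau$. Use the ellipticity of $A^\alpha_\alpha$, Young's inequality, and \eqref{garding} with a small $\varepsilon=\varepsilon(d,m,\delta_0,K)$. This fixes $\lambda_1=\varepsilon^{-2}$ and gives
$$
\bE|w(\tau)|_2^2+\bE\int_0^\tau|Dw|_2^2\,dt\leq C\,\bE\Big[|w(0)|_2^2+\int_0^\tau\big(|f|_2^2+|w|_2^2\big)dt\Big].
$$
Apply this to $\tau\wedge t$ and remove the last term by Gronwall's lemma. The supremum in \eqref{lin est} is then estimated directly from \eqref{energy}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main thm}.}
Take $\sigma_0\geq\lambda_0\vee\lambda_1$. By \eqref{noise} the noise has strength $\lambda_0\vee\lambda_1$.

We will use the following localization. Let $\Gamma_j$ be continuous adapted random fields whose laws are tight in $C([0,T]\times\bT^d)$, and let $\delta>0$. By the Arzel\`a--Ascoli theorem there are a nonrandom bound and a nonrandom modulus of continuity that each $\Gamma_j$ obeys with probability at least $1-\delta$. Let $\tau_j$ be the infimum of those $t\leq T$ for which $\Gamma_j$ violates one of them on $[0,t]\times\bT^d$, with $\inf\emptyset=T$. Then $\tau_j$ is a stopping time and $P(\tau_j<T)\leq\delta$. The bound and the modulus are valid on $[0,\tau_j)\times\bT^d$.

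\smallskip
{\bf Step 1.} (Uniqueness)
Let $u$ and $\bar u$ be regular solutions. Then $w=u-\bar u$ satisfies \eqref{lin eqn} with $\Pi=I$, $f=0$ and
\begin{equation}\label{A def}
A^\alpha_\beta=\int_0^1a^\alpha_\beta\big(t,x,\vartheta Du+(1-\vartheta)D\bar u\big)\,d\vartheta .
\end{equation}
Localize the single field $(Du,D\bar u)$. Before the resulting time $\tau$, the function $Dw$ is bounded and $A$ has a nonrandom modulus of continuity. By Lemma \ref{lin lem}, $w=0$ on $[0,\tau]$. Since $\delta$ is arbitrary, $u=\bar u$.

The same argument applies to $1_{\Omega_0}w$ with $\Omega_0\in\cF_0$. Thus two regular solutions coincide on the event where their initial data coincide.

\smallskip
{\bf Step 2.} (Existence)
If $a$ is smooth, let $a_{(j)}=a$. Otherwise let $a_{(j)}$ be the mollification of $a$ in $(x,\xi)$ at scale $1/j$. Then $a_{(j)}$ is smooth and satisfies our assumptions with $2L$ in place of $L$, and $a_{(j)}\to a$ locally uniformly. Let $\Pi_j$ be the convolution with $\zeta_{1/j}$. Let $u_j$ be the solution from Lemma \ref{app lem} for $a_{(j)}$, $\Pi_j$ and the initial value $\Pi_ju_0$. Its derivatives are bounded, so $S(-1)<\infty$. Hence Corollary \ref{apriori} applies to $u_j$, with constants independent of $j$.

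By \eqref{main est} and the continuity of $X$, the laws of the fields $Du_j$ are tight. Fix $\delta>0$ and let $\tau_j$ be the corresponding stopping times. The function $u_j$ solves \eqref{main eqn} with the additional flux
$$
f_j^\alpha=a_{(j)}^\alpha(t,x,Du_j^\alpha,\Pi_jDu_j')-a^\alpha(t,x,Du_j).
$$
For $t<\tau_j$ we have $|f_j|\leq\varepsilon_j$, where the numbers $\varepsilon_j\to0$ are nonrandom. Apply Lemma \ref{lin lem} to $u_j-u_l$, with $\Pi=I$, $f=f_j-f_l$ and coefficients as in \eqref{A def}. We obtain
$$
\bE\sup_{t\leq\tau_j\wedge\tau_l}|u_j(t)-u_l(t)|_2^2\leq C\,\bE|\Pi_ju_0-\Pi_lu_0|_2^2+C(\varepsilon_j+\varepsilon_l)^2\to0,\qquad j,l\to\infty .
$$
Since $P(\tau_j\wedge\tau_l<T)\leq2\delta$ and $\delta$ is arbitrary, $u_j$ is a Cauchy sequence in probability in $C([0,T];L_2)$. By \eqref{main est} and interpolation, $u_j$ and $Du_j$ converge uniformly on $[0,T]\times\bT^d$ in probability. The limit $u$ is a regular solution of \eqref{main eqn}. By Fatou's lemma it satisfies \eqref{main est} and $S(-1)\leq C(1+U)$.

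\smallskip
{\bf Step 3.} (Smoothness)
Let $a$ be smooth and $|\nu|=k\geq1$. The function $w=t^kD^\nu u_j$ vanishes at $t=0$ and satisfies \eqref{lin eqn} with
$$
\Pi=\Pi_j,\qquad A^\alpha_\beta=a^\alpha_\beta(t,x,Du_j^\alpha,\Pi_jDu_j').
$$
Before $\tau_j$ these coefficients have a nonrandom modulus of continuity independent of $j$. The free term $f$ has two parts. One is $t^k$ times the remainder in Lemma \ref{chain}. The other is $kt^{k-1}D\Delta^{-1}D^\nu u_j$, which is well defined because $D^\nu u_j$ has mean zero. Thus for $t<\tau_j$ and every $\varepsilon>0$,
$$
|f|_2\leq\varepsilon t^k|D^{k+1}u_j|_2+C_\varepsilon+kt^{k-1}|D^ku_j|_2 .
$$
Put $V_k=\bE\int_0^{\tau_j}t^{2k}|D^{k+1}u_j|_2^2\,dt$, which is finite by Lemma \ref{app lem}. Lemma \ref{lin lem}, summed over $\nu$, gives
$$
\bE\sup_{t\leq\tau_j}t^{2k}|D^ku_j|_2^2+V_k\leq C\varepsilon^2V_k+C_\varepsilon+CV_{k-1},
$$
where $C$ does not depend on $\varepsilon$ and no constant depends on $j$. We have $V_0\leq C$. Taking $\varepsilon$ small and using induction on $k$, we see that the left side is bounded uniformly in $j$.

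Since $\delta$ is arbitrary, the variables $\sup_{t\leq T}t^k|D^ku_j|_2$ are bounded in probability, uniformly in $j$. By lower semicontinuity, $\sup_{t\leq T}t^k|D^ku|_2<\infty$ (a.s.) for every $k$. As $u\in C([0,T];L_2)$, interpolation and the Sobolev embedding complete the proof. \qed

\section{Proofs of Theorems \ref{mono thm} and \ref{sharp thm}}

\noindent{\bf Proof of Theorem \ref{mono thm}.}
By \eqref{energy} and \eqref{mono}, any two weak solutions satisfy
\begin{equation}\label{contr}
|u(t)-\bar u(t)|_2^2+2\delta_0\int_0^t|Du-D\bar u|_2^2\,dr\leq|u(0)-\bar u(0)|_2^2 .
\end{equation}
This gives uniqueness. Let $u_j$ be the regular solution with initial value $\zeta_{1/j}*u_0$. By \eqref{contr}, $u_j$ converges in $C([0,T];L_2)\cap L_2((0,T);W^1_2)$ to a weak solution $u$ with initial value $u_0$.

Since $Du_j$ has mean zero, we may subtract $a(t,0,0)$ from the flux in \eqref{energy}. Then \eqref{mono} and Assumption \ref{as con} give $\sup_{t\leq T}|u_j(t)|_2\leq|u_0|_2+C$. Hence
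$$
\|\zeta_\varepsilon*Dv_j\|_{[0]}\leq C\varepsilon^{-1-d/2}(1+|u_0|_2),\qquad 0<\varepsilon<1.
$$
By Step 2 above, $S(-1)<\infty$ for each $u_j$. So Lemma \ref{key lem} yields, with $q=1+s+d/2$,
$$
S(t_1)\leq\frac12S(t_0)+C(t_1-t_0)^{-q/2}(1+|u_0|_2),\qquad0\leq t_0<t_1\leq1\wedge T .
$$
Put $t'=(t_*\wedge1)/2$ and choose $\vartheta\in(0,1)$ with $\vartheta^{-q/2}<2$. Iterating along the times $t'\vartheta^i$, $i=0,1,\dots$, and using $S(0)<\infty$, we obtain $S(t')\leq C(1+|u_0|_2)$ uniformly in $j$. Now \eqref{mono est} follows from \eqref{embed} and Fatou's lemma.

Finally, let $a$ be smooth. On $[t_*,T]$ the solution $u$ is regular, and $u(t_*)\in C^{1+\gamma}$ (a.s.). The process $X_{t_*+t}-X_{t_*}$ has the properties \eqref{split} and \eqref{strength} relative to $\cF_{t_*+t}$. We can therefore apply Theorem \ref{main thm} from time $t_*$ on, with $(\gamma/2,\gamma,4(d+2)/\gamma)$ in place of $(\gamma,s,p)$, after increasing $\sigma_0$ accordingly. As the initial value take $1_{\Omega_U}u(t_*)$, where $\Omega_U=\{|u(t_*)|_{C^{1+\gamma}}\leq U\}$. The resulting solution is smooth in $x$ for $t>t_*$. By Step 1 above it coincides with $u$ on $\Omega_U$. It remains to let $U\to\infty$ and $t_*\to0$. \qed

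\medskip
\noindent{\bf Proof of Theorem \ref{sharp thm}.}
Let $u$ be a weak solution and let $k\geq1$ be an integer. Denote by $z(t)\in\mathbf{C}^2$ the Fourier coefficient of $v(t)$ at the mode $ke_1$. Put $\mu=4\pi^2k^2$ and $\phi_t=2\pi k(X^2_t-X^1_t)\cdot e_1$. Then
\begin{equation}\label{ode}
\dot z^1=-\mu(z^1+2e^{i\phi}z^2),\qquad\dot z^2=-\mu(z^2+2e^{-i\phi}z^1).
\end{equation}

(i) The function $q=-2\operatorname{Re}(\overline{z^1}z^2)$ satisfies $q\leq|z|^2$. By \eqref{ode},
$$
\dot q=\mu\big(-2q+4|z|^2\cos\phi\big)\geq\mu q\qquad\text{whenever }|\phi|\leq1/2 .
$$
Take the smooth function
$$
u_0=(1,-1)\sum_{k\geq1}2c_k\cos(2\pi kx^1),\qquad c_k=e^{-(\log k)^2},
$$
so that $q(0)=2c_k^2$. Choose $\vartheta\in(1/H,2)$ and put $t_k=k^{-\vartheta}$. The paths of $X$ are H\"older continuous of every order below $H$, so $\sup_{t\leq t_k}|\phi_t|\to0$ (a.s.) as $k\to\infty$. Hence for large $k$,
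$$
|u(t_k)|_2^2\geq q(t_k)\geq2c_k^2\exp(4\pi^2k^{2-\vartheta}).
$$
The right side tends to infinity, while $t_k\to0$. This contradicts the continuity of $u$ in $L_2$.

(ii) Take $u_0=2(1,-1)\cos(2\pi kx^1)$, and put
$$
y_1=\bE|z|^2,\qquad y_2=2\,\bE\operatorname{Re}(e^{i\phi}\overline{z^1}z^2).
$$
By \eqref{ode}, $z$ is bounded on $[0,T]$ by a nonrandom constant. Since $\langle\phi\rangle_t=2\mu\sigma^2t$, It\^o's formula gives
$$
\dot y=-\mu\begin{pmatrix}2&4\\4&2+\sigma^2\end{pmatrix}y,\qquad y(0)=(2,-2).
$$
If $\sigma^2<6$, this symmetric matrix has a negative eigenvalue. The entries of the corresponding eigenvector have opposite signs, so it is not orthogonal to $y(0)$. As $|y_2|\leq y_1$, we get $\bE|z(T)|^2\geq c\,e^{ck^2T}$ with $c>0$ independent of $k$. On the other hand, \eqref{main est} would bound $\bE|z(T)|^2$ by a power of $k$. \qed

\end{document}
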